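\documentclass[11pt]{amsart}
\usepackage{amssymb,times,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Leg}{\Lambda}
\newcommand{\aug}{\epsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbf H}
\newcommand{\slN}{\mathfrak{sl}_N}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assump}[thm]{Assumptions}
\numberwithin{equation}{subsection}

\title{Legendrian contact homology obstructs smooth slice disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

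\begin{document}

\begin{abstract}
If a link of standard Legendrian unknots bounds disjoint smooth disks in the $4$-ball, then the linearized contact homology between any two of its components vanishes. More generally, suppose that the components of a smoothly slice Legendrian link have $\tb=-1$ and at most one ruling of genus zero each. We prove that the link has an augmentation with the linearized homology of a union of disjoint Lagrangian disks. For links whose components have two cusps and no self-crossings we also construct the Lagrangian disks, so that smooth and Lagrangian sliceness are equivalent.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Holomorphic curve invariants of a Legendrian link $\Leg\subset(\R^3,\xi_{std})$ are built to obstruct Lagrangian surfaces. For example, Avdek's planar diagram algebra $PDA$ \cite{Av} obstructs exact fillings in which prescribed pieces of $\Leg$ bound disjoint surfaces. The usual constraint on \emph{smooth} surfaces is the slice-Bennequin inequality \cite{Rud}. It involves only classical invariants, and it allows a knot with $\tb=-1$ and rotation number zero to be slice. This article shows that in this borderline case the differential of the Chekanov-Eliashberg algebra is a smooth obstruction.

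Write $\Leg=\Leg_1\sqcup\dots\sqcup\Leg_k$ and $\F=\Z/2\Z$. We call $\Leg$ \emph{slice} if its components bound pairwise disjoint, smoothly embedded disks in $B^4$. Graded augmentations $\aug_i$ of the $\Leg_i$ to $\F$ combine to an augmentation $\aug$ of $\Leg$ which vanishes on mixed chords. For $i\ne j$, the chords from $\Leg_i$ to $\Leg_j$ span a summand $C_{ij}$ of the linearized complex, with homology $LCH^{\aug}(\Leg_i,\Leg_j)$.

A \emph{disk ruling} of a Legendrian knot is an oriented (that is, $2$-graded) normal ruling having one fewer switch than there are right cusps. When $\tb=-1$, the number of disk rulings is the constant term of the HOMFLY-PT polynomial \cite{Rut}.

\begin{thm}\label{Thm:Main}
Let $\Leg$ be a slice Legendrian link, each of whose components has $\tb=-1$ and at most one disk ruling. Then the $\Leg_i$ have graded augmentations $\aug_i$ to $\F$ such that for all $i$ and all $j\neq i$,
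\[
\dim LCH^{\aug_i}(\Leg_i)=1,\qquad LCH^{\aug}(\Leg_i,\Leg_j)=0.
\]
\end{thm}

These are the homologies which disjoint Lagrangian disks would produce. For $k=1$, a knot with $\tb=-1$ and a single disk ruling cannot be smoothly slice unless one of its linearized homologies has rank one.

The standard unknot has one disk ruling and one homotopy class of graded augmentations. For links of standard unknots we may therefore omit $\aug$.

\begin{cor}\label{Cor:Unknots}
If a link of standard Legendrian unknots is slice, then $LCH(\Leg_i,\Leg_j)=0$ for all $i\ne j$. If it has two components and is partitioned into them, then its planar diagram algebra has an augmentation. So for such two-component links, finiteness of either torsion $\tau_A,\tau_H$ of \cite{Av} obstructs smooth slice disks.
\end{cor}

A \emph{flying saucer} is a Legendrian knot whose front has two cusps and no crossings. For links of flying saucers, which may cross one another arbitrarily, the obstruction is complete.

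\begin{thm}\label{Thm:Saucers}
For a link $\Leg$ of flying saucers the following are equivalent:
\begin{enumerate}
\item $\Leg$ is slice.
\item $LCH(\Leg_i,\Leg_j)=0$ for all $i\ne j$.
\item The $\Leg_i$ bound pairwise disjoint exact Lagrangian disks.
\end{enumerate}
In particular, $\Leg$ is slice as soon as its two-component sublinks are.
\end{thm}

\subsection{Background and motivation}

Cornwell, Ng, and Sivek \cite{CNS} conjectured that a slice knot with maximal Thurston-Bennequin number $-1$ bounds a Lagrangian disk. See \cite[Conjecture 1.4]{BZ} for the version with a fixed Legendrian representative. Mark and Tosun \cite{MT} prove it when the transverse pushoff is quasipositive. Theorem \ref{Thm:Main} proves what the conjecture predicts for linearized homology under a hypothesis on the HOMFLY-PT polynomial alone. Theorem \ref{Thm:Saucers} proves the link version of the conjecture for flying saucers.

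We do not prove the conjecture in general. The hypothesis on rulings is used in Proposition \ref{Prop:Open}, and we do not know whether it can be removed.

Corollary \ref{Cor:Unknots} says that the Floer homology of two standard Lagrangian disks in $B^4$ obstructs their smooth disjunction. This depends on the ambient space. Seidel's knotted spheres \cite{Se} are Lagrangians in a Stein surface which have non-zero Floer homology but can be smoothly disjoined.

\subsection{Overview of the proof}

Slice disks give a class in the $\slN$ homology of $\Leg$. When $N$ is large and the components have $\tb=-1$, this class lies in a range of degrees where $\slN$ homology can be computed from the augmentation variety of $\Leg$. It forces a Borel-Moore homology group of that variety to be non-zero. Under our hypothesis the group is generated by the stratum of a single ruling. If this stratum were not open, a principal divisor would kill its class. So it is open, and a dimension count in its tangent space shows that the mixed homology vanishes.

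\subsection{Comparison with existing work}

Links of standard unknots were studied by Mohnke \cite{Mo} with knot polynomials and by Jordan and Traynor \cite{JT} with generating families. The stratification by rulings is due to Henry and Rutherford \cite{HR}, and clasps of rulings were introduced by Atiponrat \cite{At}.

Our comparison of link homology with augmentation varieties is modeled on the theorem of Shende, Treumann, and Zaslow for positive braids \cite{STZ}, which builds on \cite{WW}. See also \cite{GL}. The extra work comes from negative crossings. We handle them with a variant of the bounded affine permutations of \cite{KLS}, the flattening of affine braids as in \cite{El}, and the partial traces of \cite{GHMN}.

\subsection{Organization of this article}

\S\ref{Sec:Setup} describes augmentation varieties in terms of flags. \S\ref{Sec:Bimodules} relates their cohomology to Soergel bimodules. Theorem \ref{Thm:Main} and its corollary are proved in \S\ref{Sec:Proof}, and Theorem \ref{Thm:Saucers} in \S\ref{Sec:Saucers}. The input from $\slN$ homology is in Appendix \ref{App:KR}.

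\section{Fronts, rulings, and flags}\label{Sec:Setup}

\subsection{Fronts in standard position}

\begin{assump}\label{Assump}
Through \S\ref{Sec:Count}, $\Leg$ is oriented, $k\geq2$, all linking numbers vanish, and each component has $\tb=-1$ and rotation number $0$.
\end{assump}

For a slice link whose components have $\tb=-1$, the linking numbers vanish, and the rotation numbers vanish by the slice-Bennequin inequality.

Label a strand of the front $+$ if it points to the right and $-$ otherwise. Fix an integer Maslov potential which is even on $+$ strands. A crossing is positive exactly when its strands have the same label, or equivalently when its degree is even.

Using Reidemeister II moves we pull all cusps to the two ends of the front and arrange them as we please. Put the $n$ left cusps in two nests, one above the other, so that the labels next to them read $-^{n-m}+^{n}-^{m}$ from bottom to top. On each component the potential rises from $\mu$ to $\mu+1$ as often as it falls back. So there are equally many left and right cusps with given component and potentials. We arrange the right end to be the mirror image of the left end, including components and potentials. Call this \emph{standard position}.

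Number the crossings $\nu=1,\dots,c$ from left to right, and let $c_\pm$ be the numbers of positive and negative ones. Then
\begin{equation}\label{Eq:tb}
c_+-c_--n=\tb(\Leg)=-k.
\end{equation}

\subsection{Pairings and affine permutations}\label{Sec:Pairings}

Let $\widetilde S_n$ be the group of bijections $f:\Z\to\Z$ with $f(j+n)=f(j)+n$. It is generated by the simple reflections $s_i$, $i\in\Z/n\Z$, and the shift $\omega(j)=j+1$. The length $\ell(f)$ counts inversions up to translation by $n$, so $\ell(\omega)=0$. The \emph{degree} of $f$ is $\frac1n\sum_{j=1}^n(f(j)-j)$.

A generic vertical line between the cusps meets the front in $2n$ labeled points. Number them $1,\dots,2n$ from the bottom and extend the labels periodically to $\Z$. List the $-$ points increasingly as $a_j$ and the $+$ points as $b_i$, with the indices $1,\dots,n$ used for points of $[1,2n]$. Set $h(j)=\min\{i:b_i>a_j\}$. This function is non-decreasing and satisfies $h(j+n)=h(j)+n$. We call any such function a \emph{profile}.

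A \emph{pairing} is a bijection between the $n$ points labeled $-$ and the $n$ points labeled $+$. It determines $f\in\widetilde S_n$, where $b_{f(j)}$ is the first translate of the partner of $a_j$ lying above $a_j$. This identifies the set of pairings with
\[
W_h=\{f\in\widetilde S_n\ :\ h(j)\le f(j)<h(j)+n\ \text{ for all } j\}.
\]
The degree of $f$ is the number of pairs whose $-$ point is the higher one. Let $W_h^q$ consist of the elements of degree $q$. The following are immediate.
\begin{enumerate}
\item[(W1)] Undoing an inversion preserves $W_h^q$. So it is a lower ideal in the Bruhat order.
\item[(W2)] A positive crossing does not change $h$. If it involves $b_i,b_{i+1}$, then $W_h^q$ is preserved by $f\mapsto s_if$. The shorter of $f$ and $s_if$ is the one in which the pairs containing $b_i$ and $b_{i+1}$ are interlaced. The same holds for $a_j,a_{j+1}$ and $fs_j$.
\item[(W3)] A negative crossing of $a_j$ and $b_i$ either \emph{raises} $h(j)$ from $i$ to $i+1$ or \emph{lowers} it from $i+1$ to $i$. On either side, call $f$ \emph{paired} if it pairs $a_j$ with $b_i$. The unpaired $f$ are exactly those which belong to $W_h$ on both sides.
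\end{enumerate}
The two ends have the same profile, so there are $c_-/2$ raising crossings. At both ends the cusps define the pairing $f_0=w_0\omega^m$, where $w_0$ is the longest element of $S_n$. There $W_h=S_n\omega^m$.

\subsection{Varieties of flags}

Varieties are reduced, defined over $\F$, and considered over $\overline\F$. Let $V$ have basis $e_1,\dots,e_{2n}$ indexed by the strands at the left end, with the $\Z/2\Z$ grading given by the labels. Let $d:V\to V$ send the upper strand of each left cusp to the lower strand, and the lower strand to $0$.

A \emph{flag} is a complete flag of $d$-invariant graded subspaces of $V$. Gaussian elimination gives an adapted homogeneous basis whose vectors are matched in pairs by $d$, and the resulting pairing depends only on the flag \cite{Ba}. Its degree is the rank of $d:V_-\to V_+$, which is $m$.

Let $F^0$ be the standard flag. Let $\overline X_\nu$ be the projective variety of sequences of flags $F^0,\dots,F^\nu$ subject to the following rule. If the $\mu$th crossing involves the heights $a,a+1$, then $F^\mu$ agrees with $F^{\mu-1}$ except possibly in dimension $a$, and its graded pieces have the labels found just after that crossing. There are two cases.
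\begin{itemize}
\item At a negative crossing there is one choice of $F^\mu$ if the pairing of $F^{\mu-1}$ is unpaired, and none otherwise.
\item At a positive crossing there is a $\PP^1$ of choices. On it the pairing takes the two values in (W2). The interlaced value occurs at a single \emph{special point}. This point depends regularly on $F^{\mu-1}$ as long as the pairing of $F^{\mu-1}$ is fixed.
\end{itemize}

Let $X\subset\overline X_c$ be the open set where consecutive flags differ and $F^c$ has the pairing $f_0$. A positive crossing $\nu$ gives a coordinate $z_\nu$ on $X$, by changing the adapted basis from $(e_a,e_{a+1})$ to $(e_{a+1}+z_\nu e_a,e_a)$. At a negative crossing we exchange the two vectors. Cancelling the right cusps one at a time, the coefficients of $d$ give invertible functions $t_1,\dots,t_n$ on $X$.

Mark one right cusp on each component, and let $\cV\subset X$ be the set where $t_a=1$ at all unmarked cusps. Its points are the A-form Morse complex sequences of \cite[\S5]{HR}. It is proved there that assigning $z_\nu$ to the $\nu$th crossing identifies $\cV$ with the variety of $2$-graded augmentations of $\Leg$. See also \cite[\S7]{NRSSZ}.

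The torus $G=\Gm^n$ acts by scaling the two basis vectors at each left cusp. Let $G_0=\Gm^k$ be the subtorus which scales whole components. The weight of $t_a$ is the difference of the characters of the two left cusps joined to that right cusp by the front. So the weights of the unmarked $t_a$ are a basis for the characters of $G/G_0$. After splitting $G$, we get an equivariant isomorphism
\begin{equation}\label{Eq:Product}
X\cong(G/G_0)\times\cV.
\end{equation}

The pairings of the $F^\nu$ form an oriented normal ruling $\rho$, so $X=\bigsqcup_\rho X_\rho$. At a positive crossing there are three possibilities. If $F^{\nu-1}$ is the special point, the crossing is a \emph{return} and $z_\nu$ is arbitrary. Otherwise the special point is $z_\nu=\zeta_\nu$, where $\zeta_\nu$ is a regular function of the earlier flags. Setting $u_\nu=z_\nu-\zeta_\nu$, the crossing is a \emph{switch} if $u_\nu\neq0$ and a \emph{departure} if $u_\nu=0$. We use these three words only for positive crossings.

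\begin{lemma}\label{Lemma:Strata}
If $\rho$ has $s$ switches and $r$ returns, then $X_\rho\cong\Gm^s\times\A^r$ and $r=(c_+-s)/2$. Moreover
\[
\dim X_\rho\ \ge\ d_0:=n-k+c_-/2,
\]
with equality exactly when $\rho$ is a union of disk rulings of the components. In that case $r=c_-/2$.
\end{lemma}

\begin{proof}
The $u_\nu$ at switches and the $z_\nu$ at returns are coordinates on $X_\rho$. By (W2) and (W3), the length of the pairing rises by one at a return, drops by one at a departure, and is otherwise constant. So there are as many returns as departures, and $\dim X_\rho=(c_++s)/2$.

Consider the graph whose vertices are the $n$ ruling disks and whose edges are the switches. Each $\Leg_i$ runs within a single component of this graph, so the graph has at most $k$ components. Hence $s\ge n-k$, with equality exactly when the graph consists of one tree for each $\Leg_i$. Now apply Equation \eqref{Eq:tb}.
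\end{proof}

\section{Bimodules associated to a front}\label{Sec:Bimodules}

\subsection{Rouquier complexes and partial traces}

We use coefficients $\mathbb Q_3$, which will also be the coefficients of \'etale cohomology. Let $R=\mathbb Q_3[x_1,\dots,x_n]$ with $\deg x_i=1$. On a bimodule, $x_i$ denotes the left action and $y_i$ the right action. The shift $(1)$ lowers internal degrees by one. Put $B_i=R\otimes_{R^{s_i}}R$ and
\[
T(\sigma_i)=[B_i\to R],\qquad T(\sigma_i^{-1})=[R\to B_i(1)],
\]
with $R$ in cohomological degree $0$. Let $\cK_n$ be the bounded homotopy category of direct sums of shifted Soergel bimodules. Infinite sums are allowed if they are finite in each degree. Tensor products define $T(\beta)\in\cK_n$ for each braid $\beta\in\Br_n$ \cite{Ro}. If $\beta$ has permutation $f$, the cohomology of $T(\beta)$ is a single shifted copy of the bimodule $R_f$, which is $R$ with $y_j=x_{f(j)}$.

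Angle brackets denote the triangulated subcategory generated by some objects and their shifts, and $\Hom^*$ denotes morphisms of all bidegrees. The identity of $B_i$ gives a map
\begin{equation}\label{Eq:Skein}
T(\sigma_i)[-2](1)\to T(\sigma_i^{-1})\quad\text{whose cone is}\quad[R\to R(1)]\in\langle R\rangle.
\end{equation}

Define $\iota:\cK_{n-1}\to\cK_n$ by $\iota M=M[x_n]$. Its right adjoint $\pi$ takes the kernel of $x_n-y_n$ termwise and then forgets $x_n$. The functor $\pi$ commutes with tensoring on either side by objects of $\cK_{n-1}$, and
\begin{equation}\label{Eq:Markov}
\pi\iota M=M[x_n],\qquad\pi T(\sigma_{n-1})\simeq T(1),\qquad\pi T(\sigma_{n-1}^{-1})\simeq0.
\end{equation}
See \cite{Kh,GHMN}. On tangle diagrams, $\iota$ will mean adding a last strand and $\pi$ closing up the last strand.

Set $\tau=\sigma_1^{-1}\cdots\sigma_{n-1}^{-1}$. Then $\tau^n$ is central and $\tau\sigma_i\tau^{-1}=\sigma_{i+1}$ for $i\le n-2$. So the extended affine braid group maps to $\Br_n$, with $\omega\mapsto\tau$ and $\sigma_0\mapsto\tau^{-1}\sigma_1\tau$. A \emph{lift} of $f\in\widetilde S_n$ is a braid obtained from a reduced word for $f$ by replacing $\omega$ with $\tau$ and each $s_i$ with $\sigma_i^{\pm1}$. Write $\delta_f$ for the lift with all signs positive and $\bar\delta_f$ for the lift with all signs negative.

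\subsection{A diagram for $\Leg$}\label{Sec:Diagram}

Start with $Y=\delta_{f_0}$ and read the crossings of the front from left to right.
\begin{enumerate}
\item At a positive crossing of $b_i,b_{i+1}$ replace $Y$ by $\sigma_iY$. At one of $a_j,a_{j+1}$ replace it by $Y\sigma_j$.
\item At a lowering crossing do nothing.
\item At a raising crossing of $a_j$ and $b_i$ replace $Y$ by
\[
\Pi_{ij}(Y)=\tau^{i-n}\,\Pi(\tau^{n-i}Y\tau^{j-n})\,\tau^{n-j},\qquad\Pi(Y)=\pi(\sigma_n\,\iota(Y)\,\sigma_n^{-2}).
\]
\end{enumerate}
Finally form $\pi^n(\delta_{f_0}^{-1}Y)$. Applied to tangles, these rules produce a link diagram $D$. Applied to Rouquier complexes, they produce a complex $\bH$ of graded vector spaces.

\begin{lemma}\label{Lemma:Diagram}
$D$ is a diagram of $\Leg$. Its writhe $w$ and its number $b$ of closing arcs satisfy $w-b=-k$.
\end{lemma}

\begin{proof}
Place $Y$ in a solid cylinder, with the incoming ends on the bottom circle and the outgoing ends on the top circle. Number the ends clockwise as seen from above. Rotation by one step is then the braid $\tau$. Slide the ends along the side of the cylinder to the middle circle, so that their lifts to its universal cover are interleaved as the $a_j$ and $b_i$ are. We claim that the resulting tangle in a ball is the part of $\Leg$ to the left of the current vertical line.

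For $m=0$, the positive half twist $\delta_{w_0}$ becomes a family of parallel chords of the middle disk, which is the nest of left cusps. The case of general $m$ differs by a cyclic renumbering.

A crossing of the front is a right-handed half twist of two neighboring ends. For ends with equal labels this is rule (1). At a lowering crossing the outgoing end passes the incoming end on the upper side, so the tangle in the cylinder is unchanged. At a raising crossing the half twist differs from such a slide by a full twist of the two ends. Renumber so that $i=j=n$. The operation $\Pi$ hooks the last outgoing strand around the last incoming one, with two negative crossings and one positive curl. Flipping the hook over removes the curl and leaves this full twist. The claim follows.

The last step glues on the mirror image of the initial tangle, which is the right end of the front. Finally $w=c_+-c_-/2$ and $b=n+c_-/2$, so Equation \eqref{Eq:tb} gives $w-b=-k$.
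\end{proof}

Smooth disks enter only through the following statement, proved in Appendix \ref{App:KR}.

\begin{prop}\label{Prop:Smooth}
If $\Leg$ is slice, then $H^0(\bH)$ is non-zero in some internal degree $\le0$.
\end{prop}

\subsection{Standard objects}

For a profile $h$ put $\cB_h^q=\langle T(\delta_f):f\in W_h^q\rangle$. Changing one sign in a lift of $f$ changes its Rouquier complex by an object of $\langle T(\delta_g):g<f\rangle$. This follows from \eqref{Eq:Skein} by induction on length, just as in the Hecke algebra. By (W1), any choice of one lift for each $f\in W_h^q$ therefore generates $\cB_h^q$.

A \emph{corner} is a pair of profiles $h,h'$ which agree except on the residue class of some $j$, where $h(j)=i$ and $h'(j)=i+1$. As in (W3), the elements of $W_h\cap W_{h'}$ are called unpaired. The paired elements of $W_h$ have $f(j)=i$, and those of $W_{h'}$ have $f(j)=i+n$. Multiplying on both sides by powers of $\omega$, and correspondingly of $\tau$, we can \emph{normalize} a corner to have $i=j=n$.

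\begin{lemma}\label{Lemma:Corner}
Let $h,h'$ be a normalized corner with $n\ge2$, and let $f\in W_h\cup W_{h'}$ have degree $q$. If $f$ is paired, let $f'\in\widetilde S_{n-1}$ be obtained by deleting the multiples of $n$ from source and target.
\begin{enumerate}
\item If $f$ is unpaired, then $0<q<n$ and $\delta_f\in\Br_{n-1}\tau^q\Br_{n-1}$. For every $0<q<n$ we have $\tau^q\in\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}$.
\item If $f(n)=n$, then $\delta_f=\delta_{f'}\in\Br_{n-1}$.
\item If $f(n)=2n$, then $T(\delta_f)\in\cB_h^{q-1}$. Also $\bar\delta_f=\theta\bar\delta_{f'}$ for a fixed element $\theta\in\tau^n\Br_{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega'$ and $\tau'=\tau\sigma_{n-1}$ be the analogues of $\omega$ and $\tau$ on $n-1$ strands. For $0\le q<n$,
\begin{equation}\label{Eq:Tau}
\tau'^{\,q}=\tau^q\sigma_{n-q}\cdots\sigma_{n-1}.
\end{equation}
This proves the second assertion of (1). For $1\le j<n$ we have $1\le h(j)\le n$, and so $1\le f(j)<2n$. Hence $q$ is the number of $j\in[1,n]$ with $f(j)>n$. Recall that each element of a parabolic double coset factors through the shortest element with lengths adding.

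(1) Here $n<f(n)<2n$ and $1\le f^{-1}(n)<n$, so $0<q<n$. Choose $u\in S_{n-1}$ which sends $\{1,\dots,q\}$ to the residues of the values $f(j)>n$, and $q$ to $f(n)-n$. Then $f\in u\omega^qS_{n-1}$. As $\ell(\omega^q)=0$, the assertion follows.

(2) Write $f'=u\omega'^{\,q}v$ with $u,v\in S_{n-1}$ and lengths adding. Then
\[
f=u\,\omega^qs_{n-q}\cdots s_{n-1}\,v.
\]
This word is reduced, since exactly $q$ inversions of $f$ involve the class of $n$. Now use \eqref{Eq:Tau}.

(3) Write $f'=u\omega'^{\,q-1}v$ in the same way. Then $f=u\,s_{n-1}\cdots s_q\,\omega^q\,v$. This is reduced, since $n-q$ inversions involve the class of $n$. Equation \eqref{Eq:Tau} and the definition of $\tau$ give
\[
\sigma_{n-1}^{-1}\cdots\sigma_q^{-1}\tau^q=\theta\tau'^{\,q-1},\qquad
\sigma_{n-1}\cdots\sigma_q\tau^q=\tau^{q-1}\sigma_{n-q+1}^{-1}\cdots\sigma_{n-1}^{-1},
\]
where $\theta=\tau^n\tau'^{\,1-n}$ commutes with $\Br_{n-1}$. The first identity computes $\bar\delta_f$. By the second and the proof of (2), $\delta_f$ is a lift of the element of $W_h^{q-1}$ obtained from $f$ by changing $f(n)$ to $n$.
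\end{proof}

\begin{lemma}\label{Lemma:Orthogonal}
If $p<q$, then $\Hom^*(\cB_h^p,\cB_h^q)=0$ for every profile $h$.
\end{lemma}

\begin{proof}
We induct on $n$. For $n=1$ the set $W_h$ has one element, so there is nothing to prove. For fixed $n$ and $q$ we induct on $\sum_{j=1}^nh(j)$, starting where it is so small that $W_h^q$ is empty. Every profile $h'$ is part of a corner $h,h'$. So we assume the lemma for $h$ and prove it for $h'$.

Generate $\cB_{h'}^p$ and $\cB_{h'}^q$ using $\delta_f$ for unpaired $f$ and $\bar\delta_f$ for paired $f$. Consider the generators of $e\in W_{h'}^p$ and $f\in W_{h'}^q$. By Lemma \ref{Lemma:Corner}(3), $\cB_{h'}^p\subset\langle\cB_h^p,\cB_h^{p-1}\rangle$. This settles the case of unpaired $f$.

Suppose that $f$ is paired, and normalize the corner. If $e$ is unpaired, parts (1) and (3) of Lemma \ref{Lemma:Corner} give $0<p<n$ and
\[
\delta_e^{-1}\bar\delta_f\in\Br_{n-1}\tau^{n-p}\Br_{n-1}=\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}.
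\]
So $\Hom^*(R,T(\delta_e^{-1}\bar\delta_f))=0$ by adjunction and \eqref{Eq:Markov}. If $e$ is paired, we cancel $\theta$ and obtain $\Hom^*(T(\bar\delta_{e'}),T(\bar\delta_{f'}))[x_n]$. Both $e'$ and $f'$ belong to the profile of period $n-1$ which agrees with $h$ on $[1,n-1]$. Their degrees are $p-1<q-1$, so this group vanishes by the induction on $n$.
\end{proof}

\begin{lemma}\label{Lemma:Pi}
At a raising crossing put $\Pi'=\Pi_{ij}[2](-1)$. Then $\Pi'T(\delta_f)=0$ for paired $f$. There is a natural transformation $\mathrm{Id}\to\Pi'$ which is an isomorphism on $T(\delta_f)$ for unpaired $f$.
\end{lemma}

\begin{proof}
Normalize the corner. The first claim follows from Lemma \ref{Lemma:Corner}(2), since $\Pi(R)=\pi T(\sigma_n^{-1})=0$.

By \eqref{Eq:Skein} there is a map $T(1)[-2](1)\to T(\sigma_n^{-2})$ with cone in $\langle T(\sigma_n^{-1})\rangle$. Since $\pi(\sigma_n\iota Y)\simeq Y$, it induces $Y\to\Pi'Y$. This is an isomorphism whenever $\pi(\sigma_n\,\iota Y\,\sigma_n^{-1})=0$. For unpaired $f$ that vanishing follows from Lemma \ref{Lemma:Corner}(1), Equation \eqref{Eq:Markov}, and the relation $\sigma_n\sigma_{n-1}^{-1}\sigma_n^{-1}=\sigma_{n-1}^{-1}\sigma_n^{-1}\sigma_{n-1}$.
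\end{proof}

\subsection{Comparison with equivariant cohomology}

For a set $J$ of positive crossings, let $\overline X^J_\nu\subset\overline X_\nu$ be the closed set where $F^\mu=F^{\mu-1}$ for all $\mu\in J$ with $\mu\le\nu$. Let $U^J\subset\overline X^J_c$ be the open set where $F^c$ has the pairing $f_0$.

Fixing the pairings of all the flags paves these varieties by $G$-invariant affine spaces, each containing a fixed point. So their compactly supported equivariant cohomology $H^*_{G,c}$ is concentrated in even degrees, and geometric Frobenius acts on $H^{2e}_{G,c}$ with the single eigenvalue $2^e$. Give $H^{2e}_{G,c}$ internal degree $e$. The restriction maps, with the usual signs, form a complex
\[
E^a=\bigoplus_{|J|=a}H^*_{G,c}(U^J).
\]

\begin{prop}\label{Prop:Comparison}
The internal degree $j$ part of $H^i(\bH)$ is isomorphic to the internal degree $j+c_-/2$ part of $H^{i+n-k}(E)$.
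\end{prop}

\begin{proof}
Let $\Delta_f$ be the shift of $T(\delta_f)$ whose cohomology is $R_f$, generated in bidegree $(0,0)$. Let $\cF_h$ be the closure of $\{\Delta_f:f\in W_h^m\}$ under extensions and internal shifts. Its objects $Y$ have cohomology only in degree $0$, and $H^0Y$ is filtered by shifts of the $R_f$. Put $\cN_h=\langle\cB_h^p:p<m\rangle$.

For each $J$ define $C_\nu^J\in\cK_n$, starting from $C_0^J=\Delta_{f_0}$. At a positive crossing outside $J$, tensor with the appropriate $B_i$ on the appropriate side. At a raising crossing apply $\Pi'$. At the other crossings do nothing. The maps $B_i\to R$ make the complexes $\Hom^\bullet(\Delta_{f_0},C_c^J)$ into a cube. With $J$ placed in degree $|J|-c_+$, its total complex is homotopy equivalent to
\begin{equation}\label{Eq:Total}
\bH[c_-](-c_-/2).
\end{equation}

Let $x_i$ and $y_j$ act on $H_G^*(\overline X_\nu^J)$ by the first Chern classes of the graded pieces of $F^\nu$ at $b_i$ and $a_j$. Writing $h$ for the current profile, we construct by induction on $\nu$
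\begin{itemize}
\item an object $Y_\nu^J\in\cF_h$,
\item a map $C_\nu^J\to Y_\nu^J$ whose cone lies in $\cN_h$, and
\item a bimodule isomorphism $H^0Y_\nu^J\cong H_G^*(\overline X_\nu^J)$,
\end{itemize}
all compatible with the edge maps of the cube. Take $Y_0^J=\Delta_{f_0}$.

\emph{Positive crossings.} At a crossing in $J$ nothing changes. At a crossing outside $J$ we tensor $Y$ with $B_i$. By (W2), $B_i\otimes\Delta_f$ is an extension of internal shifts of $\Delta_f$ and $\Delta_{s_if}$, and similarly on the right. So $\cF_h$ and $\cN_h$ are preserved. By the projective bundle formula, $H_G^*$ is also tensored with $B_i$. Restriction to the section $F^\nu=F^{\nu-1}$ is induced by $B_i\to R$.

\emph{Negative crossings.} We have $\Hom^*(\Delta_e,\Delta_f)=0$ for $e$ paired and $f$ unpaired, both of degree $m$. At a raising crossing this follows from Lemma \ref{Lemma:Corner}(1),(2), adjunction, and \eqref{Eq:Markov}. At a lowering crossing it follows from Lemmas \ref{Lemma:Corner}(3) and \ref{Lemma:Orthogonal}. Hence $Y=Y_{\nu-1}^J$ lies in a functorial triangle
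\[
Y'\to Y\to Y'',
\]
where $Y'$ is an extension of paired objects and $Y''$ is an extension of unpaired ones. Set $Y_\nu^J=Y''$.

At a lowering crossing, Lemma \ref{Lemma:Corner}(3) shows that the new $\cN$ contains both $Y'$ and the old $\cN$. So the composite $C_\nu^J=C_{\nu-1}^J\to Y\to Y''$ has the required cone. At a raising crossing, Lemma \ref{Lemma:Pi} shows that $\Pi'$ carries the old $\cN$ into the new one, and that $\Pi'Y\cong\Pi'Y''\cong Y''$ naturally. This again gives the required map.

The element $x_i-y_j$ kills $R_f$ for paired $f$ and is injective on it for unpaired $f$. So $H^0Y''$ is the quotient of $H^0Y$ by its $(x_i-y_j)$-power torsion. On the geometric side, $\overline X_\nu^J$ is the closed union of the unpaired cells of $\overline X_{\nu-1}^J$. The group $H^*_{G,c}$ of a cell with last pairing $f$ is a shift of $R_f$, as one sees at its fixed point. The long exact sequences split by parity. So $H_G^*(\overline X_\nu^J)$ is the same quotient, and the induction is complete.

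\emph{The right end.} Here $W_h=S_n\omega^m$, so $\cN_h=0$ and $C_c^J\cong Y_c^J$. For $v\in S_n$ we have
\[
\Hom^*(T(\delta_{f_0}),T(\delta_{v\omega^m}))=\Hom^*(R,T(\bar\delta_{w_0v})).
\]
This is $R$ if $v=w_0$. Otherwise it is zero by \eqref{Eq:Markov}, since a non-trivial permutation has a reduced word in which its largest generator occurs once. Form the triangle $Y'\to Y_c^J\to Y''$ in which $Y'$ collects the copies of $\Delta_{f_0}$. It shows that $\Hom^\bullet(\Delta_{f_0},Y_c^J)$ has cohomology $H^0Y'$, concentrated in degree $0$. This is the submodule of $H^0Y_c^J$ killed by powers of all the $x_{f_0(j)}-y_j$. By the paving, the corresponding submodule of $H_G^*(\overline X_c^J)$ is $H^*_{G,c}(U^J)$.

So the spectral sequence of the cube has the single row $E$. Equations \eqref{Eq:Total} and \eqref{Eq:tb} give the stated degrees.
\end{proof}

\section{Slice disks and linearized homology}\label{Sec:Proof}

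\subsection{A non-trivial cycle}

For a variety $Z$, let $P_d(Z)$ be the dual of the generalized $2^d$-eigenspace of Frobenius on $H_c^{2d}(Z)$. A $d$-dimensional cycle has a class in $P_d(Z)$, which vanishes if the cycle is rationally equivalent to zero. For $Z'\subset Z$ closed, the sequence
\begin{equation}\label{Eq:RightExact}
P_d(Z')\to P_d(Z)\to P_d(Z\setminus Z')\to0
\end{equation}
is exact, because $H_c^{2d-1}(Z')$ has weights less than $2d$ \cite{De}. Also $P_d(\Gm^s\times\A^r)=0$ unless $d=s+r$. The strata $X_\rho$ arise from $X$ by repeatedly cutting into an open and a closed part. So $P_d$ vanishes on any locally closed union of strata of dimensions greater than $d$.

\begin{prop}\label{Prop:Cycle}
If $\Leg$ is slice, then $P_{d_0}(X)\ne0$.
\end{prop}

\begin{proof}
The variety $X$ is the complement in $U^\emptyset$ of the closed sets $U^{\{\nu\}}$, whose intersections are the $U^J$. So $E$ is the first page of a spectral sequence converging to $H^*_{G,c}(X)$. Its rows have distinct Frobenius eigenvalues, so it degenerates at the second page. By Propositions \ref{Prop:Smooth} and \ref{Prop:Comparison}, the eigenvalue $2^e$ occurs in $H_{G,c}^{n-k+2e}(X)$ for some $e\le c_-/2$.

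The group $H^*_{\Gm,c}(\Gm)$ is one-dimensional, lies in degree $1$, and has eigenvalue $1$. By \eqref{Eq:Product}, the eigenvalue $2^e$ therefore occurs in $H^{2e}_{G_0,c}(\cV)$. The spectral sequence $H^*(BG_0)\otimes H_c^*(\cV)\Rightarrow H^*_{G_0,c}(\cV)$ now gives $P_{e'}(\cV)\ne0$ for some $e'\le e$. By the K\"unneth formula, $P_d(X)\neq0$ for $d=e'+n-k\le d_0$. Lemma \ref{Lemma:Strata} forces $d=d_0$.
\end{proof}

\begin{prop}\label{Prop:Open}
Suppose that $\Leg$ is slice and that each component has at most one disk ruling. Then each component has exactly one, and the stratum $S$ of their union $\rho_0$ is open in $X$.
\end{prop}

\begin{proof}
By Proposition \ref{Prop:Cycle} and Lemma \ref{Lemma:Strata}, $\rho_0$ exists. The stratum $S$ has dimension $d_0$, and all other strata have larger dimension. Write $P=P_{d_0}$.

Let $Z_\nu\subset X$ be the set where $F^0,\dots,F^\nu$ have the pairings prescribed by $\rho_0$. Thus $Z_0=X$ and $Z_c=S$. At a switch of $\rho_0$ we have $Z_\nu=Z_{\nu-1}\cap\{u_\nu\ne0\}$. At a departure we have $Z_\nu=Z_{\nu-1}\cap\{u_\nu=0\}$. Otherwise $Z_\nu=Z_{\nu-1}$. The discarded sets have $P=0$, so \eqref{Eq:RightExact} shows that $P(Z_\nu)\ne0$ for every $\nu$.

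We prove by descending induction that $S$ is open in $Z_\nu$. Only a departure needs an argument. Suppose that $S$ is open in $Z_\nu$ but not in $Z_{\nu-1}$. By \eqref{Eq:RightExact}, $P(Z_{\nu-1})$ is spanned by the class of the closure $\overline S$. Moreover $S$ meets the closure $C\subset Z_{\nu-1}$ of some stratum on which $u_\nu\ne0$.

Every component of $C\cap\{u_\nu=0\}$ has dimension $\dim C-1\ge d_0$. Since $S$ is open in $Z_\nu$, a component meeting $S$ must be $\overline S$. Therefore
\[
\operatorname{div}(u_\nu|_C)=a\,\overline S+Q,\qquad a>0,
\]
where $Q$ is supported in the closed set $Z_\nu\setminus S$. That set has $P=0$. Hence $[\overline S]=0$, contradicting $P(Z_{\nu-1})\ne0$.
\end{proof}

\subsection{Counting cocycles}\label{Sec:Count}

Let $\aug$ be obtained from graded augmentations of the components. Let $K_{ij}$ be the space of cocycles of even degree in the dual of $C_{ij}$. Write $h_{ij}^a$ for the dimension of $H_a(C_{ij})$, and $h_{ij}^{ev},h_{ij}^{odd}$ for the sums over even and odd $a$. Let $c_-^{mix}$ be the number of negative crossings between distinct components.

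\begin{lemma}\label{Lemma:Count}
We have $h_{ij}^{ev}=h_{ij}^{odd}=h_{ji}^{ev}$ and
\[
\sum_{i\ne j}\dim K_{ij}=\tfrac12c_-^{mix}+\sum_{i<j}h_{ij}^{ev}.
\]
\end{lemma}

\begin{proof}
The Euler characteristic of $C_{ij}$ is the linking number, which is zero. By Sabloff duality \cite{EES,NRSSZ}, the linearized homology of $\Leg_i\cup\Leg_j$ has equal dimensions in degrees $a$ and $-a$ for $|a|\ge2$. Adding a large even constant to the potential of $\Leg_i$ separates $C_{ij}$ and $C_{ji}$ in degree from each other and from the pure chords. Hence $h_{ij}^a=h_{ji}^{-a}$.

Put $\phi(a)=(-1)^a\lfloor a/2\rfloor$. Then $\phi(a)+\phi(a-1)$ is $1$ for even $a$ and $0$ for odd $a$. Splitting $C_{ij}$ into its homology and cancelling pairs, we get
\[
\dim K_{ij}=h_{ij}^{ev}+\sum_a\phi(a)\big(\dim(C_{ij})_a-h_{ij}^a\big).
\]
Next, $\phi(a)+\phi(-a)$ is $0$ for even $a$ and $1$ for odd $a$. So
\[
\sum_{i\neq j}\dim K_{ij}=\sum_{i<j}\big(2h_{ij}^{ev}-h_{ij}^{odd}\big)+\sum_{\nu\text{ mixed}}\phi(|\nu|),
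\]
where $|\nu|$ is the degree of the crossing.

The odd function $\psi(a)=(-1)^aa/2$ agrees with $\phi$ at even $a$ and with $\phi-\frac12$ at odd $a$. It remains to show that $\sum_{\nu\text{ mixed}}\psi(|\nu|)=0$. On a vertical line, sum $\psi(\mu-\mu')$ over all pairs of strands of different components, where $\mu$ and $\mu'$ are the potentials of the upper and lower strand. This sum drops by $2\psi(|\nu|)$ at a mixed crossing and is otherwise constant. In standard position it has the same value at both ends.
\end{proof}

\begin{prop}\label{Prop:Mixed}
Under the hypotheses of Proposition \ref{Prop:Open}, the components have graded augmentations for which every $C_{ij}$ is acyclic.
\end{prop}

\begin{proof}
The switches of a disk ruling have degree zero. Indeed, potentials on the ruling disks can be matched along the tree of switches, and this produces a Maslov potential on the knot.

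Let $\aug\in S$ be the point with $u_\nu=1$ at switches and $z_\nu=0$ at returns. By induction along the front, its adapted bases are homogeneous for both component and potential. The inductive step uses that $\zeta_\nu=0$ when the two crossing strands differ in either respect. So $z_\nu\neq0$ only at pure crossings of degree zero. The point $\aug$ is defined over $\F$, so it lies in $\cV$. It thus comes from graded augmentations of the components.

The torus $G_0$ fixes $\aug$. The only coordinates of $S$ on which it acts non-trivially are those of the mixed returns. Applying the formula $r=c_-/2$ to $\Leg$ and to each component, we find $c_-^{mix}/2$ of these.

For $i\ne j$, consider an assignment which agrees with $\aug$ except on even chords from $\Leg_i$ to $\Leg_j$. It is an augmentation exactly when the difference is a cocycle. This is because a word in the differential containing two such chords must contain a mixed chord of another type, as must a word containing one such chord in the differential of a chord of another type. So $X$ contains the affine spaces $\aug+K_{ij}$.

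Since $S$ is open, each $K_{ij}$ lies in $T_\aug S$. The $K_{ij}$ have distinct non-trivial $G_0$-weights. Therefore $\sum\dim K_{ij}\le c_-^{mix}/2$, and Lemma \ref{Lemma:Count} finishes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
In a $1$-jet neighborhood of $\Leg_i$, let $\Leg_i'$ be the $1$-jet of a small Morse function $g$ with two critical points, a positive maximum and a negative minimum. It is Legendrian isotopic to $\Leg_i$ and links it $\tb+1=0$ times. So it bounds a parallel copy of the slice disk, and the doubled link is slice. Apply Proposition \ref{Prop:Mixed} to the doubled link. By Legendrian isotopy invariance, we obtain augmentations $\aug_i,\aug_i'$ for which all its mixed complexes are acyclic. This includes the second assertion of the theorem.

The complex of chords from $\Leg_i$ to $\Leg_i'$ has one generator for each chord of $\Leg_i$, and one short chord at the maximum of $g$. The short chord spans a subcomplex by action. The quotient is the complex obtained by subtracting a constant from $g$ to make it negative, since this does not change the Lagrangian projection. That is the bilinearized complex of $\Leg_i$ for $\aug_i$ and $\aug_i'$ \cite{BC,NRSSZ}. Hence the bilinearized homology has dimension one.

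Its Euler characteristic is $\tb=-1$, so it vanishes in degree $0$. The cocycle $\aug_i-\aug_i'$ is therefore exact, which means that $\aug_i$ and $\aug_i'$ are homotopic \cite[Lemma 3.1]{BG}. Bilinearized homology depends only on homotopy classes \cite{BC}, so $\dim LCH^{\aug_i}(\Leg_i)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Unknots}]
Only the assertion about $PDA$ remains. Its generators are the pure chords and the words of two mixed chords. Up to cyclic rotation, the latter form a basis of $C_{12}\otimes C_{21}$. After evaluating pure chords by $\aug$, the differential of these words is $\partial+\gamma$. Here $\partial$ is the tensor product differential, and $\gamma:C_{12}\otimes C_{21}\to\F$ counts disks with two positive punctures. The functional $\gamma$ is a cocycle \cite{Av,EES}. As $C_{12}$ is acyclic, $\gamma=\eta\circ\partial$ for some $\eta$. Assigning to each word its value under $\eta$ extends $\aug$ to $PDA$.
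\end{proof}

\section{Links of flying saucers}\label{Sec:Saucers}

We now prove Theorem \ref{Thm:Saucers}. Clearly (3) implies (1), and (1) implies (2) by Corollary \ref{Cor:Unknots}. We assume (2) and construct the disks.

\subsection{Clasps}

Take the front to be generic, and let $D_a\subset\R^2_{x,z}$ be the closed disk bounded by the front of $\Leg_a$. Over a generic $x$, the vertical sections of two such disks are disjoint, nested, or interlaced. A maximal interval over which they are interlaced begins and ends at crossings. It is a \emph{clasp} if the two overstrands belong to different components. Recall that the overstrand is the one with smaller slope.

\begin{lemma}
There are no clasps.
\end{lemma}

\begin{proof}
Suppose that $\Leg_1$ and $\Leg_2$ have a clasp, and discard the other components. Either both crossings of the clasp involve an upper and a lower branch, or neither does. So we can orient the link to make both positive. Moving the cusps into standard position does not affect the clasp or create self-crossings. The linking number is zero by (2), so Assumptions \ref{Assump} hold.

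The ruling without switches has a closed stratum $S\cong\A^{c_-/2}$ in $X=\cV$. Take $\aug=0$. The coordinate subspace of $S$ belonging to returns from $\Leg_i$ to $\Leg_j$ lies in $K_{ij}$, by $G_0$-equivariance. By Lemma \ref{Lemma:Count} and (2), $\dim K_{12}+\dim K_{21}=c_-/2$. So these inclusions are equalities, and $K_{12},K_{21}\subset S$.

Now set $z_\nu=1$ at the first crossing of the clasp. Set $z_\nu=0$ at all earlier crossings and at its second crossing. The resulting filtered complex is an extension of the complex of one saucer by that of the other. After the clasp the saucers are not interlaced, so this extension splits. We can therefore continue without further switches, using only coordinates of the same type as the first one. This gives a point of $K_{12}$ or $K_{21}$ whose ruling has a switch, a contradiction.
\end{proof}

For generic $x$, write $a\to b$ if $D_a$ and $D_b$ are interlaced over $x$ and $\Leg_a$ is the overstrand at both ends of that interval.

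\begin{lemma}\label{Lemma:Acyclic}
For every generic $x$ the relation $\to$ has no cycles.
\end{lemma}

\begin{proof}
Choose a cycle whose length $r\ge3$ is minimal over all $x$. Follow it in both directions of $x$ until one of its arrows disappears. By minimality, non-consecutive members are never interlaced during this time. A crossing between two saucers always changes whether they are interlaced. So the vertical order of the $2r$ strands stays fixed.

View the sections as chords of the circle $\R_z\cup\{\infty\}$. For each chord, the chords other than itself and its two neighbors form a connected set missing it. So they all lie on one side of it. It follows that we can number the chords $p_aq_a$ along the cycle so that their endpoints have the increasing cyclic order
\[
p_1,\ q_r,\ p_2,\ q_1,\ p_3,\ q_2,\ \dots,\ p_r,\ q_{r-1}.
\]
Whenever two neighboring endpoints belong to interlaced chords, the lower one belongs to chord $a+1$ and the upper one to chord $a$, for some $a$ modulo $r$.

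Just after a crossing the overstrand is the lower strand. So the crossing which creates the cycle gives an arrow $a+1\to a$. Just before a crossing the overstrand is the upper strand. So the crossing which destroys the cycle gives an arrow $a'\to a'+1$. These cannot both belong to a directed cycle.
\end{proof}

\subsection{Construction of the fillings}

Identify the symplectization of $\R^3$ with the set of covectors $p(dz-y\,dx)$, $p>0$, in $T^*\R^2$. Let $N_a\subset T^*\R^2$ be the union of the cone over $\Leg_a$ and the disk $D_a$ in the zero section.

Nesting is a partial order for each $x$. By a partition of unity there are functions $\lambda_a(x)>0$ with $\lambda_a>\lambda_b$ wherever the section of $D_a$ is non-empty and contained in that of $D_b$. Similarly, Lemma \ref{Lemma:Acyclic} gives functions $H_a(x)$ with $H_a'-H_b'\ge1$ on the closure of each interval on which $a\to b$. Put
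\[
\Phi_a=\lambda_a(x)z+KH_a(x).
\]

\begin{lemma}
For $K$ large, the fiberwise translates $N_a+d\Phi_a$ are pairwise disjoint.
\end{lemma}

\begin{proof}
An intersection lies over a point of $D_a\cap D_b$ and satisfies
\[
p_a+\lambda_a=p_b+\lambda_b,\qquad K(H_a'-H_b')=p_ay_a-p_by_b-(\lambda_a'-\lambda_b')z.
\]
Here $p_a\ge0$, with $p_a=0$ in the interior of $D_a$, and $y_a$ is the slope of the front. If the section of $D_a$ lies in the interior of that of $D_b$, then $p_b=0$ and the first equation fails.

In the remaining case, $x$ lies in the closure of an interval on which, say, $a\to b$. Away from crossings one of $p_a,p_b$ vanishes, so both are bounded. At a crossing $p_a-p_b$ is bounded and $y_a<y_b$. In either case the right side of the second equation has an upper bound independent of $K$, while the left side is at least $K$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{Thm:Saucers}]
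The closed sets $N_a+d\Phi_a$ are a positive distance apart, since the cones over distinct components diverge.

Each $\Leg_a$ is a standard unknot, so it has a Lagrangian disk filling $L_a$. Consider a diffeomorphism $(x,z)\mapsto(\alpha(x),\beta(x,z))$ with $\partial_z\beta>0$ which is the identity near $D_a$. Its cotangent lift preserves the symplectization and the cone over $\Leg_a$. With such a map we squeeze the projection of $L_a$ into an arbitrarily small neighborhood of $D_a$. After scaling the fibers down, $L_a$ lies arbitrarily close to $N_a$. So we may assume that the Lagrangian disks $L_a+d\Phi_a$ are pairwise disjoint. They lie in $\{p>0\}$ because $\lambda_a>0$.

It remains to restore the cylindrical ends. Translation by $d\Phi_a$ is the time one flow of the Hamiltonian $\Phi_a$. Apply instead the flow of $\chi(p/M)\Phi_a$ to $L_a$, where $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, and $M$ is large. The resulting disk agrees with $L_a+d\Phi_a$ for $p\le M/2$ and with the cone over $\Leg_a$ for $p\ge2M$. For $p\ge M/2$ its projection to $\R^3$ is within $O(1/M)$ of $\Leg_a$. So these disks are pairwise disjoint fillings, and they are exact because they are simply connected.
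\end{proof}

\appendix

\section{The input from $\slN$ homology}\label{App:KR}

Here we prove Proposition \ref{Prop:Smooth}. Write $H_N$ for the $\slN$ homology of \cite{KR}. Its dimensions, like those of $H^*(\bH)$, are the same over all fields of characteristic zero.

There is a spectral sequence from $H_N$ to the filtered homology with potential $x^{N+1}-(N+1)x$ \cite[Theorem 1.2]{Wu}. The latter lies in homological degree $0$ when all linking numbers vanish \cite{Go}. Suppose a link bounds a smooth oriented surface $\Sigma\subset B^4$ without closed components. Then the top filtration level is at least $(N-1)\chi(\Sigma)$ \cite[Theorem 1.6]{Wu}; see also \cite{Lo}. Mirroring a link dualizes $H_N$. Applying these facts to the mirror of a slice link $\Leg$, we find that $H_N(\Leg)$ is non-zero in homological degree $0$ and some quantum degree $\le-k(N-1)$. By Lemma \ref{Lemma:Diagram}, it now suffices to prove the following.

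\begin{lemma}
For $N$ large, the part of $H^i_N(D)$ in quantum degrees $\le(N-1)(w-b)$ is isomorphic to the part of $H^i(\bH)$ in internal degrees $\le0$.
\end{lemma}

\begin{proof}
We use the usual passage from matrix factorizations to bimodules \cite{Kh}. Let $\Gamma$ be a resolution of $D$, and cut its $b$ closing arcs. The cut graph has no oriented cycles, so the defining relations of its arcs and wide edges form a regular sequence. Excluding the corresponding Koszul factors replaces them by the tensor product $M_\Gamma$ of the bimodules $R$ and $B_i$. The edge maps of the cube of resolutions become those of the Rouquier complexes. A crossing of sign $\pm$ contributes $T(\sigma_i^{\pm1})$, with internal degrees doubled and a quantum shift of $\pm(N-1)$.

What remains is the tensor product of $M_\Gamma$ with one factorization
\[
R\longrightarrow R\{1-N\}\xrightarrow{\ x-y\ }R
\]
for each closing arc. The summand which uses the middle term $b$ times has total shift $(N-1)(w-b)$. Every other summand has a shift at least $N-1$ larger. The differential has quantum degree $N+1$, and the degrees of the $M_\Gamma$ are bounded below independently of $N$.

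So for large $N$, only the first summand is present in the stated range, and it receives no differential there. Its homology is the common kernel of the $b$ operators $x-y$ on $M_\Gamma$. Soergel bimodules are flat on each side, so this kernel may be taken one closing arc at a time. The result is the term of $\bH$ corresponding to $\Gamma$.
\end{proof}

\end{document}
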